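\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\bias}{\mathrm{bias}}
\newcommand{\Corr}{\mathrm{Corr}}

\title{Binary Linear Codes Are Not Locally List Decodable to Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over large alphabets, there are codes that achieve list-decoding capacity and can be list decoded locally, with a sublinear number of queries. We prove that no binary linear code does both. For every radius $\rho\in(0,1/2)$ there is a constant $c>0$ such that, at rate $1-h(\rho)-c$ or higher, a local list decoder with $q$ queries and list size $L$ must have $q\log(2L)\ge cn$. At radius $1/2-\eps$, where capacity is $\Theta(\eps^2)$, we show that local list decoding forces rate $O(\eps^3\log(1/\eps))$. Concatenated codes achieve rate $\Omega(\eps^3)$, so this determines the optimal exponent. Both bounds hold for adaptive and approximate decoders.

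The same method limits the decoding of every capacity-achieving binary linear code, including the pseudorandom puncturings of Putterman and Pyne. Even under random noise, polynomials of degree $cn$ predict a typical transmitted bit essentially no better than the received bit does. For small-bias codes near the Gilbert--Varshamov bound, low-degree polynomials fail just beyond the Johnson radius.
\end{abstract}

\section{Introduction}

A random binary linear code of rate $1-h(\rho)-\gamma$ is list decodable from a $\rho$ fraction of errors with lists of size $O(1/\gamma)$~\cite{GHK11}, and no rate above $1-h(\rho)$ is possible with small lists. Guruswami and Mosheiff~\cite{GM22}, Putterman and Pyne~\cite{PP23}, and Mosheiff, Resch, Shang and Yuan~\cite{MRSY24} showed that such codes can be sampled with $O(n)$ random bits. One motive for this work is that a more structured code might have a decoder. In particular, Putterman and Pyne ask whether their expander can be chosen so as to make decoding tractable. Efficient decoding up to capacity over a fixed alphabet is a major open problem~\cite{KR26}.

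We study which kinds of decoders can exist at capacity. Our main subject is \emph{local} list decoding~\cite{GL89,STV01}, in which each message bit is recovered from a small part of the received word. The state of knowledge is as follows.
\begin{enumerate}
\item Over large alphabets, locality costs nothing in rate. Capacity is achieved with efficient decoding~\cite{GR08} and also with local decoding~\cite{HRW20,KRSW23}.
\item Over $\F_2$, at radius $1/2-\eps$, concatenation gives rate $\Omega(\eps^3)$ for both kinds of decoding. Capacity at this radius is $\Theta(\eps^2)$.
\item The known lower bounds for local decoding at constant rate, such as~\cite{KT00,RSV21}, concern small numbers of queries. To our knowledge they do not exclude a decoder with $\sqrt n$ queries at any rate below capacity.
\end{enumerate}

\subsection{Our Contributions}

We show that over $\F_2$ locality does cost rate, at every radius. In this paper a \emph{code} is a linear map $\Enc:\F_2^k\to\F_2^n$ with $k\le n$, and its rate is $k/n$. We use a weak notion of local list decoding, which makes the impossibility results stronger.

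\begin{definition}[Local list decoding]\label{def:lld}
A code is \textbf{$(\rho,L,q,\delta)$-locally list decodable} if there are randomized oracle algorithms $A_1,\dots,A_L$ with the following property. Each takes an index $i\in[k]$ and a shared random string $\sigma$, and makes at most $q\ge1$ adaptive queries. For every $z\in\F_2^n$ and every $m$ with $\Enc(m)$ within distance $\rho n$ of $z$, with probability at least $2/3$ over $\sigma$ there is an $a\in[L]$ such that
\[
\Pr[A_a^z(i;\sigma)\ne m_i]\le\delta ,
\]
where the probability is over a uniform $i\in[k]$ and the private coins of $A_a$.
\end{definition}

There is no bound on running time, and a $\delta$ fraction of the message may be lost altogether. A local list decoder in the usual sense satisfies the definition for any $\delta>0$ after $O(\log(1/\delta))$ repetitions, with any preprocessing queries counted in $q$.

\begin{theorem}[A gap to capacity at every radius]\label{thm:gap}
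For every $\rho\in(0,1/2)$ there is $c>0$ such that the following holds for all large $n$. If a code of rate at least $1-h(\rho)-c$ is $(\rho,L,q,c)$-locally list decodable, then
\[
q\log(2L)\ge cn .
\]
\end{theorem}

Thus with lists of constant size, recovering one message bit requires reading a constant fraction of the received word. At high noise we determine the loss in rate up to a logarithmic factor.

\begin{theorem}[The optimal exponent is three]\label{thm:cubic}
There are absolute constants $C,c>0$ such that the following holds for every $\eps\in(0,1/4]$ and all $n$ large in terms of $\eps$. If a code of rate at least $C\eps^3\log(1/\eps)$ is $(1/2-\eps,L,q,1/20)$-locally list decodable, then
\[
q\log(2L)\ge \frac{ck}{\log(1/\eps)} .
\]
\end{theorem}

For comparison, concatenate the $\F_2$-linear locally list-recoverable codes of Hemenway, Ron-Zewi and Wootters~\cite{HRW20}, at rate $\Omega(\eps)$, with a binary linear inner code of rate $\Omega(\eps^2)$. This gives rate $\Omega(\eps^3)$ with $q,L\le n^\beta$ for any fixed $\beta>0$. So concatenation is optimal for local list decoding up to the factor $\log(1/\eps)$. We do not use this construction in any proof.

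Our method also covers algorithms that read the whole word but compute polynomials of low degree. This is a standard model for spectral and message-passing algorithms~\cite{SW22}. Let $m$ be uniform, and let $y\in\{\pm1\}^n$ be given by
\begin{equation}\label{eq:channel}
y_j=(-1)^{\Enc(m)_j}\,\xi_j ,
\end{equation}
where the $\xi_j\in\{\pm1\}$ are independent with mean $\theta$. This is the binary symmetric channel with error probability $(1-\theta)/2$. For a linear functional $\lambda:\F_2^k\to\F_2$, define
\[
\Corr_D(\lambda)=\max\bigl\{\E[f(y)(-1)^{\lambda(m)}] \;:\; f\in\R[y],\ \deg f\le D,\ \E[f(y)^2]\le1\bigr\}.
\]
We write $\Enc_j$ for the functional $m\mapsto\Enc(m)_j$. The trivial estimator $f(y)=y_j$ shows that $\Corr_1(\Enc_j)\ge\theta$.

\begin{theorem}[Low-degree polynomials at capacity]\label{thm:lowdeg}
For every $\rho\in(0,1/2)$ and $\zeta>0$ there is $c>0$ such that the following holds for all large $n$. If a code of rate at least $1-h(\rho)-c$ is $(\rho,2^{cn})$-list decodable, then for $\theta=1-2\rho$ and $D\le cn$,
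\[
\frac1n\sum_{j=1}^n\Corr_D(\Enc_j)^2\le\theta^2+\zeta .
\]
\end{theorem}

Theorems~\ref{thm:gap} and~\ref{thm:lowdeg} apply to the capacity-achieving binary codes of~\cite{PP23} for every choice of expander and mother code. Finally, we obtain a result for small-bias codes.

\begin{theorem}[Low-degree polynomials and the Johnson radius]\label{thm:johnson}
Let $a\in(0,1/2]$ and $\theta\in(0,1)$, and let $n$ be large. Suppose that every nonzero message has an encoding of relative weight in $[\frac{1-a}2,\frac{1+a}2]$, and that the rate is at least $2^{16}\theta^2(a+\theta^2)\log(1/a)$. Then for $D\le\theta^2(a+\theta^2)n$,
\[
\frac1n\sum_{j=1}^n\Corr_D(\Enc_j)^2\le2^{17}(a+\theta^2).
\]
\end{theorem}

Ta-Shma's codes~\cite{TS17} have rate $a^{2+o(1)}$, so the theorem applies to them at some $\theta=a^{1/2+o(1)}$. The Johnson radius corresponds to $\theta=a^{1/2}$.

\paragraph{Techniques and earlier ideas.}
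A local decoder yields short linear relations inside a random set of coordinates. Adding these relations one at a time produces relations of intermediate, linear length. We show that a list-decodable code of high rate has too few relations of such lengths.

Several ingredients come from earlier work. The comparison of noise with erasures is a low-degree form of information percolation~\cite{PW20,AB20}. Bounding low-degree quantities through the overlap of two random signals is the approach of~\cite{BEHSWZ22}. Our bound near capacity is a Delsarte-type inequality~\cite{Del73}, with a test function modeled on Sidelnikov's improvement of the Elias bound~\cite{Sid75}.

\paragraph{What we do not prove.}
We do not resolve whether binary codes can be decoded to capacity in polynomial time. Algebraic algorithms, such as the recent Reed--Solomon decoder of~\cite{BCPZZ26}, need not be local or of low degree, and our results do not exclude them. Our proofs also use linearity of the code. We leave open the nonlinear case, and whether the logarithm in Theorem~\ref{thm:cubic} can be removed.

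\subsection{Overview}

Section~\ref{sec:prelims} introduces recovery sets and relates them to decoding from random noise. Section~\ref{sec:high} proves Theorem~\ref{thm:cubic}, which shows the strategy in its simpler setting. Section~\ref{sec:main} proves Theorem~\ref{thm:gap}. Sections~\ref{sec:random} and~\ref{sec:bias} prove Theorems~\ref{thm:lowdeg} and~\ref{thm:johnson}. Two elementary estimates are proved in Appendix~\ref{app:omitted}.

\section{Preliminaries}\label{sec:prelims}

Logarithms are in base two, and $h$ is the binary entropy function. For $x\in\F_2^n$ we write $\wt(x)$ for its number of ones, and $\bias(x)=1-2\wt(x)/n$. For $S\subseteq[n]$ let $\chi_S(x)=(-1)^{\sum_{j\in S}x_j}$. A code is \emph{$(\rho,L)$-list decodable} if every Hamming ball of radius $\rho n$ contains the encodings of at most $L$ messages. Since we count messages, we need not assume that $\Enc$ is injective.

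\subsection{Properties of Local List Decoders}

\begin{lemma}\label{lem:list}
For $\delta\le1/2$, a $(\rho,L,q,\delta)$-locally list decodable code is $(\rho,\frac32L\,2^{h(\delta)k})$-list decodable.
\end{lemma}

\begin{proof}
Fix $z,\sigma,a$ and let $P_i=\Pr[A_a^z(i;\sigma)=1]$. Let $M$ be the set of messages with $\sum_i|P_i-m_i|\le\delta k$. If $m$ is uniform on $M$ and $\pi_i=\Pr[m_i=1]$, then
\[
\E|P_i-m_i|=\pi_i(1-P_i)+(1-\pi_i)P_i\ge\min(\pi_i,1-\pi_i).
\]
By subadditivity and concavity of entropy, $\log|M|\le\sum_ih(\pi_i)\le h(\delta)k$. So each $\sigma$ serves at most $L2^{h(\delta)k}$ messages. Each message in the ball around $z$ is served with probability at least $2/3$.
\end{proof}

\subsection{Random Sets of Coordinates}

A \emph{$p$-random set} $J\subseteq[n]$ contains each coordinate independently with probability $p$.

\begin{theorem}[Harris's inequality~\cite{Har60}]\label{thm:harris}
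If $J$ is $p$-random and $F_1,\dots,F_s$ are nonnegative increasing functions of $J$, then $\E[\prod_bF_b(J)]\ge\prod_b\E[F_b(J)]$.
\end{theorem}

\subsection{Recovery Sets}

\begin{definition}
A set $S\subseteq[n]$ is a \textbf{recovery set} for a linear functional $\lambda$ if $\sum_{j\in S}\Enc_j=\lambda$. We write $N_u(\lambda)$ for the number of recovery sets for $\lambda$ of size $u$.
\end{definition}

Every set recovers exactly one functional. This correspondence is linear when sets are added by symmetric difference. The recovery sets for $0$ are the supports of dual codewords. For uniform $m$,
\begin{equation}\label{eq:orth}
\E_m\bigl[(-1)^{\lambda(m)}\chi_S(\Enc(m))\bigr]=
\begin{cases}1&\text{if $S$ is a recovery set for $\lambda$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
By a union bound, a $p$-random set contains a recovery set for $\lambda$ of size $u$ with probability at most $p^uN_u(\lambda)$.

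\begin{lemma}[From noise to erasures]\label{lem:erasure}
Consider the channel~\eqref{eq:channel} with $\theta\in(0,1)$, and let $J$ be $\theta^2$-random. For every $\lambda$ and $D$,
\[
\Corr_D(\lambda)^2\le\Pr[J\text{ contains a recovery set for $\lambda$ of size at most $D$}].
\]
\end{lemma}

\begin{proof}
Let $f$ have degree at most $D$ and $\E[f(y)^2]\le1$. Since $y_j^2=1$, we may take $f=\sum_{|S|\le D}f_S\prod_{j\in S}y_j$ to be multilinear. Put $\xi'_j=1/\theta$ for $j\in J$ and $\xi'_j=0$ otherwise, and let $y'_j=(-1)^{\Enc(m)_j}\xi'_j$. The $\xi'_j$ are independent with mean $\theta$ and second moment $1$, as are the $\xi_j$. By multilinearity,
\[
\E[f(y')(-1)^{\lambda(m)}]=\E[f(y)(-1)^{\lambda(m)}],\qquad \E[f(y')^2]=\E[f(y)^2]\le1 .
\]
For fixed $J$ we have $f(y')=\sum_{S\subseteq J}f_S\,\theta^{-|S|}\chi_S(\Enc(m))$. By~\eqref{eq:orth}, its correlation with $(-1)^{\lambda(m)}$ is zero unless the event $W$ in the statement holds. Hence
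\[
\bigl|\E[f(y)(-1)^{\lambda(m)}]\bigr|=\bigl|\E[\mathbf 1_W\,f(y')(-1)^{\lambda(m)}]\bigr|\le\sqrt{\Pr[W]}
\]
by the Cauchy--Schwarz inequality.
\end{proof}

Suppose a randomized algorithm makes at most $D$ adaptive queries to $y$ and outputs $\pm1$. Its expected output is an average of decision trees of depth $D$, so it is a polynomial of degree at most $D$ that is bounded by $1$ on $\{\pm1\}^n$. Its correlation with $(-1)^{\lambda(m)}$ is therefore at most $\Corr_D(\lambda)$.

\section{Local List Decodability at High Noise}\label{sec:high}

We prove Theorem~\ref{thm:cubic} by comparing a lower bound and an upper bound on $\theta^{2u}N_u(\lambda)$. The lower bound holds at every radius, and we use it again in Section~\ref{sec:main}. The number of queries enters only through the condition $qr\le t/8$, which is why we can handle linearly many queries.

\begin{lemma}[Local decoders give many recovery sets]\label{lem:lower}
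Let a code be $(\rho,L,q,\delta)$-locally list decodable, with $\delta<1/2$. Let $\theta\in(0,1)$ be such that the channel~\eqref{eq:channel} makes at most $\rho n$ errors with probability at least $3/4$. Let $r,t$ be positive integers such that $r$ divides $t$, $8qr\le t\le k/2$, and
\[
\eta:=2\log\frac1{1-2\delta}+\frac{2\log(2L)}r\le\frac13 .
\]
Then there are a functional $\lambda$ and an integer $u\in[t/8,t/4]$ with
\[
\theta^{2u}N_u(\lambda)\ge 2^{-\eta t-r}/t^2 .
\]
\end{lemma}

\begin{proof}
Let $D=qr$ and $s=t/r$, and let $J$ be $\theta^2$-random. We identify $T\subseteq[k]$ with the functional $\sum_{i\in T}m_i$. Call $T$ \emph{visible} if $J$ contains a recovery set for it of size at most $D$. For $B\subseteq[k]$, let $V_B(J)$ be the span of the visible subsets of $B$.

\medskip\noindent\emph{Step 1: blocks of message bits.}
We claim that there are disjoint sets $B_1,\dots,B_s\subseteq[k]$ of size $r$, each satisfying
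\begin{equation}\label{eq:block}
\E_J\bigl[2^{\dim V_B(J)-r}\bigr]\ge2^{-\eta r}.
\end{equation}
We choose them in turn. Let $B$ be a uniform $r$-subset of the indices not yet used. Run the decoder on the channel output $y$. With probability at least $\frac34\cdot\frac23=\frac12$ over $(m,y,\sigma)$, some $A_a$ has average error at most $\delta$. Fix such $m,y,\sigma,a$, and draw the elements of $B$ one at a time. Each is drawn from at least $k/2$ indices, so $A_a$ errs on it with conditional probability at most $2\delta$. Thus $A_a$ is correct on all of $B$ with probability at least $(1-2\delta)^r$.

By averaging, there are a fixed $B$ and a fixed $a$ for which the outputs $\hat m_i=A_a^y(i;\sigma)$ satisfy
\[
\Pr[\hat m_i=m_i\text{ for all }i\in B]\ge\frac{(1-2\delta)^r}{2L}=2^{-\eta r/2}.
\]
For a uniform $T\subseteq B$, the left side equals $\E_T\,\E\bigl[(-1)^{\sum_{i\in T}(\hat m_i+m_i)}\bigr]$. The bits $\hat m_i$ with $i\in B$ are computed with at most $D$ queries in total, so this is at most $\E_T[\Corr_D(T)]$. By Cauchy--Schwarz and Lemma~\ref{lem:erasure},
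\[
2^{-\eta r}\le\E_T[\Corr_D(T)^2]\le\Pr_{T,J}[T\text{ is visible}]\le\E_J\bigl[2^{\dim V_B(J)-r}\bigr].
\]
This proves~\eqref{eq:block}.

\medskip\noindent\emph{Step 2: all blocks at once.}
Let $V=\bigoplus_bV_{B_b}(J)$. Each $\dim V_{B_b}(J)$ is increasing in $J$, so Theorem~\ref{thm:harris} gives $\E[2^{\dim V-t}]\ge2^{-\eta t}$. Let $T$ be a uniform subset of $B_1\cup\dots\cup B_s$, independent of $J$. Since $\eta\le1/3$ and $t\ge8$,
\begin{equation}\label{eq:inV}
\Pr[T\in V\text{ and }\dim V\ge t/2]\ge2^{-\eta t}-2^{-t/2}\ge2^{-\eta t}/2 .
\end{equation}

\medskip\noindent\emph{Step 3: reaching an intermediate size.}
Fix $J$ with $d=\dim V\ge t/2$. Choose a basis of each $V_{B_b}(J)$ consisting of visible sets, and list these bases in the order of the blocks as $T_1,\dots,T_d$. Let $S_1,\dots,S_d\subseteq J$ be recovery sets for them of size at most $D$. The $S_i$ are linearly independent because the $T_i$ are. Hence their union $U$ has at least $d\ge t/2$ elements.

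Conditioned on $T\in V$, we have $T=\sum_i\alpha_iT_i$ with independent uniform $\alpha_i\in\F_2$. Each element of $U$ lies in $\sum_i\alpha_iS_i$ with probability $1/2$. So with probability at least $1/3$, this sum has at least $|U|/4\ge t/8$ elements. The sizes of the partial sums $\sum_{i\le j}\alpha_iS_i$ start at zero and change by at most $D$ in each step. In that event, therefore, some partial sum has size in $[t/8,t/8+D)$.

This partial sum is a subset of $J$, and it recovers a functional in the family
\[
\mathcal F(T)=\bigl\{\,(T\cap(B_1\cup\dots\cup B_{b-1}))\cup T' \;:\; b\in[s],\ T'\subseteq B_b\,\bigr\}.
\]
The family does not depend on $J$, and it has at most $s2^r$ members. By~\eqref{eq:inV}, there is a fixed $T$ such that, with probability at least $2^{-\eta t}/6$, the set $J$ contains a recovery set for a member of $\mathcal F(T)$ with size in $[t/8,t/8+D)$. A union bound over the members and the $D$ possible sizes gives $\lambda$ and $u$ with
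\[
\theta^{2u}N_u(\lambda)\ge\frac{2^{-\eta t}}{6\,s2^rD}.
\]
Finally, $D\le t/8$ gives $u\le t/4$ and $6sD\le t^2$.
\end{proof}

The upper bound at high noise uses only that few codewords are biased.

\begin{lemma}[Few recovery sets at high noise]\label{lem:upperhigh}
Let $a\in(0,1/2]$ and $p\in(0,1)$, and suppose that $\Pr_m[|\bias(\Enc(m))|>a]\le2^{-k/2}$. Then for every $\lambda$ and every integer $u$ with
\[
2^{14}p(a+p)n\le u\le\frac{k}{2\log(1/a)},
\]
we have $p^uN_u(\lambda)\le2^{1-5u}$.
\end{lemma}

\begin{proof}
Let $K_u(x)=\sum_{|S|=u}\chi_S(x)$. By~\eqref{eq:orth}, $N_u(\lambda)\le\E_m|K_u(\Enc(m))|$.

The number $K_u(x)$ is the coefficient of $z^u$ in $\prod_j(1+(-1)^{x_j}z)$. For complex $w$ we have $|1+w|\le\exp(\mathrm{Re}\,w+|w|^2/2)$. If $|\bias(x)|\le a$, the product therefore has modulus at most $\exp(|z|an+|z|^2n/2)$. Cauchy's estimate on the circle $|z|=2^7p$ gives
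\[
p^u|K_u(x)|\le2^{-7u}\exp(2^7pan+2^{13}p^2n)\le2^{-7u}e^u\le2^{-5u}.
\]
For every other $x$,
\[
p^u|K_u(x)|\le p^u\binom nu\le\Bigl(\frac{epn}u\Bigr)^u\le\Bigl(\frac e{2^{14}a}\Bigr)^u\le2^{-5u}\,2^{k/2}.
\]
The second case has probability at most $2^{-k/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Let $C=2^{25}$, $\ell=\log(1/\eps)$ and $r=\lceil100\log(2L)\rceil$. It suffices to show that $qr>k/(32\ell)$, so suppose otherwise. Choose a multiple $t$ of $r$ in $[k/(4\ell),k/(2\ell)]$. Then $8qr\le t\le k/2$.

Let $\theta=3\eps$. The channel has error probability $1/2-3\eps/2$, so for large $n$ it meets the hypothesis of Lemma~\ref{lem:lower}. Also $\eta\le2\log(10/9)+1/50<1/3$. We obtain $\lambda$ and $u\in[t/8,t/4]$ with
\[
\theta^{2u}N_u(\lambda)\ge2^{-t/3-t/8}/t^2\ge2^{-4u}/(64u^2).
\]

Now let $a=2\eps$ and $p=\theta^2$. A word with $|\bias|>a$ is within distance $(1/2-\eps)n$ of the all-zeros or the all-ones word. By Lemma~\ref{lem:list}, at most $3L\,2^{h(1/20)k}$ messages have such an encoding. This is at most $2^{k/2}$ for large $n$, because $h(1/20)<0.29$ and $\log L\le k/100$. Moreover,
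\[
2^{14}p(a+p)n\le2^{20}\eps^3n\le\frac k{32\ell}\le u\le\frac k{8\ell}\le\frac k{2\log(1/a)} .
\]
So Lemma~\ref{lem:upperhigh} gives $\theta^{2u}N_u(\lambda)\le2^{1-5u}$. Since $u\to\infty$ with $n$, the two bounds contradict each other.
\end{proof}

Lemma~\ref{lem:upperhigh} says nothing unless $\theta$ is small. In the next section we replace it with a bound that is useful at every radius.

\section{Local Decoders Do Not Reach Capacity}\label{sec:main}

We deduce Theorem~\ref{thm:gap} from the following bound.

\begin{theorem}[Few recovery sets near capacity]\label{thm:upper}
For every $\rho\in(0,1/2)$ there are $\Lambda>(1-2\rho)^2$ and $\tau>0$ such that the following holds. For every $(\rho,L)$-list decodable code, every $\lambda$, and every integer $u\in[\sqrt n,\tau n]$,
\[
N_u(\lambda)\le L\cdot2^{(1-h(\rho))n-k+o(n)}\cdot\Lambda^{-u},
\]
where the $o(n)$ term depends only on $\rho$.
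\end{theorem}

The important point is the strict inequality $\Lambda>(1-2\rho)^2$. The proof has three steps.
\begin{enumerate}
\item We construct a permutation-invariant distribution $\nu$ on $\F_2^n$ that has nonnegative Fourier coefficients and gives no point mass above $2^{-h(\rho)n}$. Its Fourier coefficients at level $u$ are at least $\Lambda^u$.
\item We use list decodability to show that $\nu$ gives the whole code mass at most about $L\,2^{-h(\rho)n}$.
\item We combine these facts by Fourier inversion.
\end{enumerate}
The sum of two independent random words of weight $\rho n$ has bias about $(1-2\rho)^2$, which is just short of what the first step needs. We take slightly heavier words and correlate them. Spending $O(\kappa\log(1/\kappa))n$ bits of entropy on the correlation increases the bias by $\Omega(\sqrt\kappa)$, which is a net gain for small $\kappa$.

\subsection{Analysis}

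For a distribution $\nu$ on $\F_2^n$, let $\hat\nu(S)=\E_{x\sim\nu}[\chi_S(x)]$, so that $\nu(x)=2^{-n}\sum_S\hat\nu(S)\chi_S(x)$. We need two elementary estimates, proved in Appendix~\ref{app:omitted}.

\begin{lemma}\label{lem:kraw}
Let $\beta\in(0,1]$, $0<\tau\le\beta^2/4$ and $u\le\tau n$. For $x\in\F_2^n$ with $\bias(x)=b$, let $Q_u(b)$ be the average of $\chi_S(x)$ over sets $S$ of size $u$. Then $Q_u(-b)=(-1)^uQ_u(b)$, and:
\begin{enumerate}
\item if $b\ge\beta$, then $Q_u(b)\ge(b-2\tau/\beta)^u>0$;
\item if $|b|\le\beta$, then $|Q_u(b)|\le(2\beta)^u$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:shell}
In a $(\rho,L)$-list decodable code, for $\omega\in(\rho,1-\rho)$, at most $L\cdot2^{(h(\omega)-h(\rho))n+O_\rho(\sqrt n)}$ messages have an encoding of weight $\omega n$.
\end{lemma}

We now construct the distribution.

\begin{lemma}\label{lem:nu}
For every $\rho\in(0,1/2)$ there are $\Lambda\in((1-2\rho)^2,1)$ and $\tau_0,u_0>0$ such that, for all large $n$, there is a permutation-invariant distribution $\nu$ on $\F_2^n$ with:
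\begin{enumerate}
\item $\hat\nu(S)\ge0$ for every $S$;
\item $\nu(x)\le2^{-h(\rho)n}$ for every $x$;
\item $\hat\nu(S)\ge\Lambda^{|S|}$ whenever $|S|$ is even and $u_0\le|S|\le\tau_0n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\kappa\in(0,1/4]$, define $s\in(\rho,1/2)$ by
\[
h(s)=h(\rho)+2\kappa\log\bigl(e(1+1/\kappa)\bigr).
\]
Then $s=\rho+O_\rho(\kappa\log(1/\kappa))$. Hence we can fix $\kappa$ so small that
\[
\Lambda_2:=(1-2s)^2+s(1-s)\sqrt\kappa>(1-2\rho)^2 .
\]
Fix $\Lambda$ and $\Lambda_1$ with $(1-2\rho)^2<\Lambda<\Lambda_1<\Lambda_2$.

Let $\ell=\lceil\kappa n\rceil$ and $s_n=\lceil sn\rceil/n$, and let $\Omega$ be the set of words of weight $s_nn$. Viewing $w\in\Omega$ as a real $0/1$ vector, define the unit vector
\[
v_w=\frac{w-s_n\mathbf 1}{\sqrt{n\,s_n(1-s_n)}} .
\]
For $w,w'\in\Omega$ let $U=\langle v_w,v_{w'}\rangle$. The two words have $ns_n^2+ns_n(1-s_n)U$ common ones, so
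\begin{equation}\label{eq:biasU}
\bias(w+w')=(1-2s_n)^2+4s_n(1-s_n)\,U .
\end{equation}
Below, $\E$ refers to independent uniform $w,w'\in\Omega$. Let $Z=\E[U^{2\ell}]$, and let $\Pr^*$ be the distribution on pairs with density $U^{2\ell}/Z$. We define $\nu$ to be the law of $w+w'$ under $\Pr^*$. It is permutation invariant.

\medskip\noindent\emph{Item 1.} We have
\[
Z\,\hat\nu(S)=\E\bigl[\chi_S(w)\chi_S(w')U^{2\ell}\bigr]=\bigl\|\E[\chi_S(w)\,v_w^{\otimes2\ell}]\bigr\|^2\ge0 .
\]

\noindent\emph{Item 2.} We bound $Z$ as in the Welch bound~\cite{Wel74}. The matrix $\E[v_w^{\otimes\ell}(v_w^{\otimes\ell})^{\top}]$ is positive semidefinite, has trace $1$, and has squared Frobenius norm $Z$. Its image consists of symmetric tensors, so its rank is at most $\binom{n+\ell}\ell$. Hence
\begin{equation}\label{eq:Z}
Z\ge\binom{n+\ell}{\ell}^{-1}\ge\bigl(e(1+1/\kappa)\bigr)^{-\ell}\ge(\kappa/4)^\ell .
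\end{equation}
Item 1 implies $\nu(x)\le\nu(0)=1/(|\Omega|Z)$. Since $|\Omega|=2^{h(s)n+o(n)}$, the second bound in~\eqref{eq:Z} and the choice of $s$ give $\nu(0)\le2^{-h(\rho)n}$ for large $n$.

\medskip\noindent\emph{Item 3.} Let $\alpha=\sqrt\kappa/4$. By~\eqref{eq:Z}, $\Pr^*[|U|<\alpha]\le\alpha^{2\ell}/Z\le4^{-\ell}$. The mean of $U$ under $\Pr^*$ is $\|\E[v_w^{\otimes(2\ell+1)}]\|^2/Z\ge0$. Writing $P=\Pr^*[U\ge\alpha]$ and using $U\le1$, we get
\[
0\le P+\alpha4^{-\ell}-\alpha(1-P-4^{-\ell}),
\]
and so $P\ge\alpha/4$. By~\eqref{eq:biasU}, for large $n$,
\[
\Pr_{x\sim\nu}[\bias(x)\ge\Lambda_1]\ge\alpha/4 .
\]

Let $\beta=\Lambda/4$, and choose $\tau_0\le\beta^2/4$ with $2\tau_0/\beta\le(\Lambda_1-\Lambda)/2$. Let $|S|=u\le\tau_0n$ be even. By permutation invariance, $\hat\nu(S)=\E_{x\sim\nu}[Q_u(\bias(x))]$. By Lemma~\ref{lem:kraw}, $Q_u(b)$ is nonnegative for $|b|\ge\beta$, and it is at least $-(\Lambda/2)^u$ otherwise. Therefore
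\[
\hat\nu(S)\ge\frac\alpha4\Bigl(\frac{\Lambda+\Lambda_1}2\Bigr)^u-\Bigl(\frac\Lambda2\Bigr)^u .
\]
This is at least $\Lambda^u$ once $u$ exceeds a constant $u_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take $\nu$ from Lemma~\ref{lem:nu}, and let $\tau=\tau_0/2$. We first claim that
\begin{equation}\label{eq:mass}
\sum_{m}\nu(\Enc(m))\le L\cdot2^{-h(\rho)n+o(n)} .
\end{equation}
At most $2L$ messages have an encoding of weight at most $\rho n$ or at least $(1-\rho)n$, and each contributes at most $2^{-h(\rho)n}$. For any other weight $\omega n$, permutation invariance gives $\nu(x)\le\binom n{\omega n}^{-1}\le(n+1)2^{-h(\omega)n}$ for each $x$ of that weight. Multiplying by the bound of Lemma~\ref{lem:shell} and summing over the weights proves~\eqref{eq:mass}.

Now let $u$ be even with $u_0\le u\le\tau_0n$. By items 1 and 3 of Lemma~\ref{lem:nu}, and by~\eqref{eq:orth},
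\[
\Lambda^uN_u(\lambda)\le\sum_{S\text{ recovers }\lambda}\hat\nu(S)
=\E_m\Bigl[(-1)^{\lambda(m)}\sum_S\hat\nu(S)\chi_S(\Enc(m))\Bigr]
\le2^{n-k}\sum_m\nu(\Enc(m)).
\]
With~\eqref{eq:mass}, this proves the theorem for even $u$. For odd $u$, the injection $S\mapsto S+\{1\}$ gives
\[
N_u(\lambda)\le N_{u-1}(\lambda+\Enc_1)+N_{u+1}(\lambda+\Enc_1),
\]
which loses only a constant factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Take $\Lambda$ and $\tau$ from Theorem~\ref{thm:upper}. Fix $\theta\in(1-2\rho,1)$ with $\theta^2<\Lambda$, and put
\[
g=\log(\Lambda/\theta^2),\qquad \eta_0=\min\Bigl(\frac g{32},\frac18\Bigr),\qquad \tau_1=\min\Bigl(\tau,\frac{1-h(\rho)}4\Bigr).
\]
Choose $c>0$ so small that
\[
c\le\frac{\eta_0^2\tau_1}{10},\qquad 2\log\frac1{1-2c}\le\frac{\eta_0}2,\qquad 2c+h(c)<\frac{g\tau_1}{32}.
\]
Suppose that a code of rate at least $1-h(\rho)-c$ is $(\rho,L,q,c)$-locally list decodable with $q\log(2L)<cn$.

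Let $r=\lceil4\log(2L)/\eta_0\rceil$, so that $qr\le5cn/\eta_0\le\eta_0\tau_1n/2$. Choose a multiple $t$ of $r$ in $[\tau_1n/2,\tau_1n]$. Then $r\le qr\le\eta_0t\le t/8$ and $t\le k/2$. The parameter $\eta$ of Lemma~\ref{lem:lower} is at most $\eta_0$. The channel has error probability below $\rho$, so that lemma applies for large $n$. It gives $\lambda$ and $u\in[t/8,t/4]$ with
\[
\theta^{2u}N_u(\lambda)\ge2^{-2\eta_0t-o(n)}\ge2^{-gt/16-o(n)}.
\]

By Lemma~\ref{lem:list}, the code is $(\rho,L')$-list decodable with $\log L'\le(c+h(c))n$. So Theorem~\ref{thm:upper} gives
\[
\theta^{2u}N_u(\lambda)\le2^{-gu+(2c+h(c))n+o(n)}\le2^{-gt/8+(2c+h(c))n+o(n)} .
\]
Together these imply $g\tau_1n/32\le gt/16\le(2c+h(c))n+o(n)$, contrary to the choice of $c$.
\end{proof}

\section{Low-Degree Decoding from Random Noise}\label{sec:random}

We turn to Theorem~\ref{thm:lowdeg}. An estimator that improves on the received bit must use short dual codewords, and we add these up as in Lemma~\ref{lem:lower}.

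\begin{lemma}\label{lem:dual}
Let $\theta\in(0,1)$, $p=\theta^2$ and $\zeta>0$. Suppose that $\frac1n\sum_j\Corr_D(\Enc_j)^2\ge p+\zeta$. Then for every $v$ with $0<v\le p\zeta n/4$, there is an integer $u\in[v,v+D+1]$ such that
\[
p^uN_u(0)\ge\frac{p\zeta}{2(D+2)} .
\]
\end{lemma}

\begin{proof}
Let $J$ be $p$-random. Let $W_j$ be the event that $J\setminus\{j\}$ contains a recovery set for $\Enc_j$ of size at most $D$. By Lemma~\ref{lem:erasure}, $\Corr_D(\Enc_j)^2\le\Pr[j\in J]+\Pr[W_j]$. Hence $\sum_j\Pr[W_j]\ge\zeta n$.

Let $\mathcal S$ be the family of recovery sets for $0$ of size at most $D+1$ inside $J$, and let $U$ be their union. The events $W_j$ and $j\in J$ are independent, and together they imply $j\in U$. So $\E|U|\ge p\zeta n$. Since $|U|\le n$, we have $|U|\ge p\zeta n/2$ with probability at least $p\zeta/2$.

The sum of a uniformly random subfamily of $\mathcal S$ has expected size $|U|/2$. In the event above, some subfamily therefore has a sum of size at least $v$. One of its partial sums has size in $[v,v+D+1]$, and it is a recovery set for $0$ inside $J$. A union bound over the at most $D+2$ possible sizes completes the proof.
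\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lowdeg}]
Take $\Lambda$ and $\tau$ from Theorem~\ref{thm:upper}. Let $p=(1-2\rho)^2$, $g=\log(\Lambda/p)$ and $\tau_1=\min(p\zeta/4,\tau/2)$. Choose $c>0$ with $c<\tau_1$ and $2c<g\tau_1$.

Suppose the conclusion fails. For large $n$, Lemma~\ref{lem:dual} with $v=\tau_1n$ gives $u\in[\tau_1n,\tau n]$ with $p^uN_u(0)\ge2^{-o(n)}$. Theorem~\ref{thm:upper} gives $p^uN_u(0)\le2^{2cn-g\tau_1n+o(n)}$, a contradiction.
\end{proof}

\section{Low-Degree Decoding of Small-Bias Codes}\label{sec:bias}

For small-bias codes we use the high-noise bound in place of Theorem~\ref{thm:upper}.

\begin{proof}[Proof of Theorem~\ref{thm:johnson}]
Let $p=\theta^2$, $\zeta=2^{16}(a+p)$ and $v=p\zeta n/4=2^{14}p(a+p)n$. If the conclusion fails, then the average squared correlation exceeds $p+\zeta$. For large $n$ we have $D+1\le v$, so Lemma~\ref{lem:dual} gives $u\in[v,2v]$ with $p^uN_u(0)\ge2^{-o(n)}$.

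Only the zero message has an encoding with $|\bias|>a$. The assumption on the rate gives $2v\le k/(2\log(1/a))$. So Lemma~\ref{lem:upperhigh} applies and gives $p^uN_u(0)\le2^{1-5v}$, a contradiction.
\end{proof}

\begin{remark}
The proof uses the bias only through the hypothesis of Lemma~\ref{lem:upperhigh}. It therefore applies, with $a=2\eps$, to every $(1/2-\eps,2^{k/2-1})$-list decodable code with $\eps\le1/4$. If such a code has rate at least $C\eps^3\log(1/\eps)$, then at noise rate $1/2-\eps$, polynomials of degree $\eps^3n$ have average squared correlation $O(\eps)$ with the transmitted bits. So the bound of Theorem~\ref{thm:cubic} on the rate holds for low-degree decoders as well.
\end{remark}

\appendix
\section{Omitted Proofs}\label{app:omitted}

\begin{proof}[Proof of Lemma~\ref{lem:kraw}]
Complementing $x$ negates $b$ and multiplies $\chi_S(x)$ by $(-1)^u$, which gives the symmetry. Next, multiply $\chi_S(x)$ by $(-1)^{x_i}$ for a uniform $i\in[n]$ and average over $|S|=j$. This gives $nb\,Q_j=(n-j)Q_{j+1}+jQ_{j-1}$, that is,
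\[
Q_0=1,\qquad Q_1=b,\qquad Q_{j+1}=\frac{b\,Q_j-(j/n)\,Q_{j-1}}{1-j/n}.
\]

For item 1, let $b'=b-2\tau/\beta$, and note that $b'\ge\beta/2$. We show by induction that $Q_j\ge b'Q_{j-1}>0$ for $1\le j\le u$. This holds for $j=1$. If it holds for $j<u$, then $Q_{j-1}\le2Q_j/\beta$. The numerator above is then at least $b'Q_j$, and the denominator lies in $(0,1]$.

For item 2, the bound $|Q_j|\le(2\beta)^j$ holds for $j=0,1$. Since $\tau\le\beta^2/4\le1/4$, induction gives
\[
|Q_{j+1}|\le\frac43\Bigl(2\beta^2+\frac{\beta^2}4\Bigr)(2\beta)^{j-1}\le(2\beta)^{j+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shell}]
We may assume that $n$ is large. Let $\rho'=\rho-1/\sqrt n$, and choose $\pi\in[0,1]$ with $\pi(1-\rho')+(1-\pi)\rho'=\omega$. Let $Y$ and $W$ be independent words whose coordinates are independent and equal to $1$ with probability $\pi$ and $\rho'$, respectively. Then $Y+W$ equals any given word of weight $\omega n$ with probability $2^{-h(\omega)n}$.

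Let $G$ be the event $|\wt(W)-\rho'n|\le\sqrt n$. Condition on $Y+W=x$, where $\wt(x)=\omega n$. The coordinates of $W$ remain independent, and the mean of $\wt(W)$ is
\[
\omega n\Pr[W_1=1\mid Y_1+W_1=1]+(1-\omega)n\Pr[W_1=1\mid Y_1+W_1=0]=\rho'n .
\]
The variance is at most $n/4$, so $G$ has conditional probability at least $3/4$. If $A$ messages have an encoding of weight $\omega n$, it follows that
\[
\tfrac34A\,2^{-h(\omega)n}\le\sum_m\Pr[Y+W=\Enc(m)\text{ and }G].
\]
Now fix $Y$. The event $G$ implies $\wt(W)\le\rho n$, so at most $L$ messages contribute to the sum. Each contributes the probability of a single value of $W$ with weight $\rho n-O(\sqrt n)$, which is $2^{-h(\rho)n+O_\rho(\sqrt n)}$. Rearranging gives the claim.
\end{proof}

\end{document}
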